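\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}

\title{On the Uniform Limits of Holonomies and of Word Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textit{A based loop in the base of a principal bundle with compact structure group $G$ defines a $G$-valued function of the connection, its holonomy. We study the functions which are uniform limits of holonomies of single loops. The main result is a Stone--Weierstrass theorem for an arbitrary group of continuous $G$-valued functions on a compact space: its closure contains the exponential of every function which passes a test on pairs of points. For word maps on $G$, and for holonomies of piecewise analytic loops, this accounts for the whole closure, which is a Banach--Lie group. For simple $G$, simply connected or adjoint, it follows that every closed, connected, automorphism-invariant set containing the identity is a limit of images of word maps, and that every automorphism-invariant probability measure is a limit of word measures.}
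\end{abstract}

Consider a smooth principal bundle $P\to M$ whose structure group $G$ is a compact Lie group, and write $\mathcal A$ for its space of smooth connections. Once a point $o\in M$ and a point of the fibre above it are chosen, every piecewise $C^1$ loop $\gamma$ at $o$ has a holonomy $U(\gamma,A)\in G$ for each $A\in\mathcal A$. Concatenating and reversing loops multiplies and inverts the functions $U(\gamma,\cdot)$, so these functions form a group. The holonomy approach to gauge theory, which goes back to \cite{kobayashi} and is surveyed in \cite{meneses}, takes them as its basic variables.

There are two basic questions about the map $\gamma\mapsto U(\gamma,\cdot)$. The first is which loops give the same function. Tlas \cite{tlas} answered it for $C^1$ loops and semi-simple $G$: exactly the thinly homotopic ones. The second is which functions are obtained. This paper is about the second question, up to uniform approximation. We do not allow sums of holonomies, or insertions of fixed group elements. Each approximant is the holonomy of one loop, and it has to serve for all connections at once.

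The question is already of interest when $G$ is connected and the loops are confined to a finite embedded graph. The holonomies of $d$ free generators of its fundamental group can be prescribed arbitrarily. The holonomy of any other loop is then a \emph{word map} $w:G^d\to G$, obtained by substituting elements of $G$ into an element $w$ of the free group. So we are asking in particular for the closure of the word maps in $C(G^d,G)$.

It is convenient to treat both situations together. Let $X$ be a compact Hausdorff space, let $\Gamma$ be a subgroup of $C(X,G)$, and let $\overline\Gamma$ be its uniform closure. For word maps $X=G^d$. For holonomies of a class $\mathcal L$ of loops, $X$ is the closure of the image of $\mathcal A$ in $G^{\mathcal L}$, and uniform convergence on $X$ is the same as uniform convergence on $\mathcal A$. For $x,y\in X$ put
\[
H_x=\overline{\{f(x):f\in\Gamma\}}\subset G,\qquad
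H_{x,y}=\overline{\{(f(x),f(y)):f\in\Gamma\}}\subset G\times G .
\]
Let $\fh_x,\fh_{x,y}$ be the Lie algebras of these compact groups, and let
\[
\fs_x=[\fh_x,\fh_x],\qquad \fs_{x,y}=[\fh_{x,y},\fh_{x,y}]
\]
be their semi-simple parts. The two projections of $\fs_{x,y}$ are $\fs_x$ and $\fs_y$.

If $e^{t\xi}\in\overline\Gamma$ for all real $t$, then $(\xi(x),\xi(y))\in\fh_{x,y}$ for all $x,y$. This condition contains gauge covariance, and it keeps the values in the closure of the holonomy group. It cannot be sufficient, because abelian holonomies are rigid: two distinct word maps on $U(1)$ are at distance $2$. We are led to the following notion.

\begin{definition}
A continuous function $\xi:X\to\fg$ is \emph{admissible} if $(\xi(x),\xi(y))\in\fs_{x,y}$ for all $x,y\in X$.
\end{definition}

The admissible functions form a closed Lie subalgebra of $C(X,\fg)$. The earlier work closest to our question is the following.

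\begin{itemize}
\item[i-] For finite non-abelian simple groups the picture is complete. The main tools are Hall's theorem on generating tuples \cite{hall} and the use of commutators as logical gates \cite{maurer}. Ab\'ert \cite{abert} showed that the probabilities with which words vanish are dense in $[0,1]$. Lubotzky \cite{lubotzky} showed that the images of word maps are exactly the automorphism-invariant subsets containing the identity.
\item[ii-] For connected semi-simple groups, Borel \cite{borel} proved that non-trivial word maps are dominant. This is what \cite{tlas} uses to detect a loop which is not thin.
\item[iii-] Ashtekar and Lewandowski \cite{ashtekar} described the $C^*$-algebra generated by the Wilson loops of piecewise analytic loops. Sums are allowed there. An enlargement of the group of loops to an infinite dimensional Lie group was proposed in \cite{dibartolo}, but the resulting holonomies need not be gauge covariant \cite{schilling}.
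\item[iv-] In ensemble control \cite{li,agrachev} one steers a continuum of systems with a single control. Time is continuous there, so one-parameter subgroups are available from the start. A group of word maps is countable and has none.
\item[v-] Thom \cite{thom} discovered that non-trivial word maps on $U(n)$ can be uniformly close to the identity, so that they do not form a discrete set. Later work concerns the speed of this convergence \cite{elkasapy,kuperberg,yehuda,keren}. We know of no earlier description of the closure.
\end{itemize}

We prove the following.

\begin{itemize}
\item[a-] For any $G$, $X$ and $\Gamma$, the exponential of every admissible function lies in $\overline\Gamma$ (Theorem \ref{thm:main}).
\item[b-] For word maps, and for holonomies of piecewise analytic loops with $G$ connected, $\overline\Gamma$ consists exactly of the products $ge^\xi$ with $g\in\Gamma$ and $\xi$ admissible. It is a Banach--Lie group whose Lie algebra is that of the admissible functions (Theorem \ref{thm:closure}).
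\item[c-] A continuous map $G^d\to G$ is a uniform limit of word maps if and only if it is homotopic to a word map through continuous pointwise limits of word maps (Theorem \ref{thm:closure}).
\item[d-] For simple $G$, simply connected or adjoint, the limits of word images and of word measures are subject only to the evident restrictions (Theorem \ref{thm:simple}). This is the counterpart for compact Lie groups of the theorems of Lubotzky and Ab\'ert.
\end{itemize}

Three comments on these statements:

\begin{itemize}
\item Admissibility is easy to check. For $G=SU(2)$ it says that $\xi$ transforms covariantly with the $SO(3)$ holonomy and vanishes wherever the holonomy group is not dense.
\item Statement [a] applies to the holonomies of any group of piecewise $C^1$ loops. We do not prove the converse [b] in that generality.
\item We give no estimate for the length of the approximating loops.
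\end{itemize}

Throughout, $G$ is realized as a closed subgroup of $U(n)$. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Hilbert--Schmidt norm. The latter gives an invariant inner product on $\fg$. Inequalities between functions on $X$ are meant at every point, and $\log$ is the principal logarithm. With $[f,g]=fgf^{-1}g^{-1}$, unitary matrices satisfy
\begin{equation}\label{eq:comm}
\|[f,g]-1\|=\|fg-gf\|\le 2\,\|f-1\|\,\|g-1\| .
\end{equation}
Comparison with the scalar exponential and logarithm series gives the usual Campbell--Hausdorff estimate. If $z_1,\dots,z_r\in\fg$ and $\sum|z_i|\le s\le\frac14$, then $e^{z_1}\cdots e^{z_r}=e^z$ with $z\in\fg$ depending continuously on the $z_i$, and
\begin{equation}\label{eq:bch}
\Big|z-\sum z_i\Big|\le 2s^2 .
\end{equation}

The first difficulty is that a closed subgroup of $C(X,G)$ can have small elements without having one-parameter subgroups, since the normalized logarithms of the small elements need not converge. We overcome it with words which halve a small element while nearly preserving its shape. The underlying device, approximating $\frac12$ by polynomials with integer coefficients, is classical in scalar approximation theory \cite{ferguson}. Put
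\[
\phi(t)=\prod_{m=1}^\infty(1-t^m)^{12},\qquad 0\le t\le1 .
\]
This function is continuous, is positive on $[0,1)$, and vanishes at $1$. For $u\in G$ define a symmetric operator on $\fg$ by
\[
R_u=2\Ad_u+2\Ad_u^{-1}-3=1-2(\Ad_u-1)^*(\Ad_u-1).
\]
If $\|u-1\|\le\frac14$ then $\|\Ad_u-1\|\le\frac12$, and so $\frac12\le R_u\le 1$.

\begin{theorem}\label{thm:halving}
There are words $W_0,W_1,\dots$ in two letters, independent of $G$ and $X$, with the following property. Let $u\in C(X,G)$ and $\zeta\in C(X,\fg)$ satisfy $\|u-1\|\le\frac14$ and $|\zeta|\le10^{-4}$. Then
\[
W_k(u,e^\zeta)=e^{2^{-k}\eta_k},\qquad \eta_k\in C(X,\fg),\qquad |\eta_k|\le2|\zeta|,
\]
and the $\eta_k$ converge uniformly to a function $\eta$ which satisfies
\begin{equation}\label{eq:eta}
|\eta-\phi(R_u)\zeta|\le 3000\,|\zeta|^2 .
\end{equation}
For every real $t$, the function $e^{t\eta}$ lies in the closed group generated by $u$ and $e^\zeta$.
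\end{theorem}

\begin{proof}
Since $2z+2z^{-1}-3$ is congruent to $1$ modulo $2$, the Laurent polynomial
\[
\tfrac12\big(1-(2z+2z^{-1}-3)^m\big)=\sum_j c_{m,j}z^j
\]
has integer coefficients. They satisfy $\sum_j|c_{m,j}|\le7^m$. Let $m_k=1+\lfloor k/12\rfloor$ and define
\[
W_0(u,v)=v,\qquad W_{k+1}=\prod_j u^j\,W_k^{\,c_{m_k,j}}\,u^{-j},
\]
where the product is taken in increasing order of $j$.

We construct the $\eta_k$ by induction, starting from $\eta_0=\zeta$. Suppose $\eta_0,\dots,\eta_k$ have been found and are bounded by $2|\zeta|$. Then $W_{k+1}(u,e^\zeta)$ is the product of the exponentials of the elements $c_{m_k,j}2^{-k}\Ad_u^j\eta_k$. The sum of their norms is at most $7^{m_k}2^{-k}|\eta_k|\le 14|\zeta|<\frac14$, and their sum is $2^{-k-1}(1-R_u^{m_k})\eta_k$. By (\ref{eq:bch}),
\begin{equation}\label{eq:rec}
\eta_{k+1}=(1-R_u^{m_k})\eta_k+r_k,\qquad
|r_k|\le 4\cdot 2^{-k}\,49^{m_k}|\eta_k|^2\le 784\,(0.7)^k|\zeta|^2 .
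\end{equation}
Here we used $49^{1/12}<1.4$. The bounds on the right add up, over all $k$, to at most $3000|\zeta|^2\le|\zeta|$. As $1-R_u^{m_k}$ is a contraction, $|\eta_{k+1}|\le2|\zeta|$, and the induction continues.

Let $\phi_{j,k}(t)=\prod_{j\le i<k}(1-t^{m_i})$. Solving (\ref{eq:rec}) gives
\[
\eta_k=\phi_{0,k}(R_u)\zeta+\sum_{j<k}\phi_{j+1,k}(R_u)\,r_j .
\]
As $k\to\infty$, the function $\phi_{j,k}$ decreases on $[0,1]$ to a limit $\phi_j$. This limit is continuous on $[0,1)$, where the product converges locally uniformly. It is continuous at $1$ because $0\le\phi_j(t)\le1-t^{m_j}$. By Dini's theorem the convergence is uniform, so $\phi_{j,k}(R_u)\to\phi_j(R_u)$ uniformly on $X$. All these operators are contractions, and the bounds on the $r_j$ are summable. Hence $\eta_k$ converges uniformly to
\[
\eta=\phi_0(R_u)\zeta+\sum_j\phi_{j+1}(R_u)r_j .
\]
Since $\phi_0=\phi$, this proves (\ref{eq:eta}). Finally, $W_k(u,e^\zeta)^{\lfloor2^kt\rfloor}\to e^{t\eta}$ uniformly.
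\end{proof}

We shall use the following non-commutative Stone--Weierstrass theorem, due to Fell \cite[Theorem 1.4]{fell}.\footnote{For matrix-valued functions it also follows from Kaplansky's theorem that a liminal $C^*$-algebra has no proper rich subalgebra \cite[\S11.1]{dixmier}. The functions satisfying the two-point condition form a $C^*$-algebra whose irreducible representations are contained in point evaluations, and $\mathcal B$ is rich in it.}

\medskip
\noindent\textit{Let $\mathcal B$ be a closed $*$-subalgebra of $C(X,M_N(\mathbb C))$ and let $F\in C(X,M_N(\mathbb C))$. If for all $x,y\in X$ some element of $\mathcal B$ agrees with $F$ at $x$ and at $y$, then $F\in\mathcal B$.}
\medskip

We now come to the main result.

\begin{theorem}\label{thm:main}
Let $G$ be a compact Lie group, $X$ a compact Hausdorff space and $\Gamma$ any subgroup of $C(X,G)$. If $\xi$ is admissible, then $e^\xi\in\overline\Gamma$.
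\end{theorem}

\begin{proof}
Let
\[
\fl=\{\eta\in C(X,\fg): e^{t\eta}\in\overline\Gamma\text{ for all }t\in\mathbb R\}.
\]
By the Lie product formula, $\fl$ is a closed real subspace. It is invariant under $\Ad_f$ for $f\in\overline\Gamma$, and hence $[\fl,\fl]\subset\fl$. Its set of values $\fl(x)$ at a point $x$ is an $H_x$-invariant subspace of $\fh_x$. We must show that $\xi\in\fl$, and we do this in four steps.

For the first two steps, fix a point $x$ with $\fs_x\ne0$ and a minimal non-zero $H_x$-invariant subspace $\fm\subset\fs_x$. It is an ideal, so it is semi-simple. Let $Q\subset\Aut(\fm)$ be the image of $H_x$, and let $\pi:\Gamma\to Q$ be given by $\pi(f)=\Ad_{f(x)}|_{\fm}$. The image of $\pi$ is dense. The Lie algebra of $Q$ is $\ad\fm\cong\fm$, and $Q$ acts irreducibly on it. The identity component $Q^0$ has trivial centralizer in $Q$, because an automorphism which commutes with all $\ad z$ fixes all $z\in\fm$. Call $f\in\Gamma$ \emph{visible} if $\pi(f)\ne1$.

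\medskip
\textit{Step 1: There are visible elements of $\Gamma$ arbitrarily close to $1$, uniformly on $X$.}

This step is a variant of Thom's theorem \cite{thom}.

We claim that if $f$ and $g$ are visible, then $[f,hgh^{-1}]$ is visible for some $h\in\Gamma$. Otherwise $\pi(f)$ would centralize the closed normal subgroup $N$ of $Q$ generated by $\pi(g)$. The group $N$ is not finite, since a finite normal subgroup centralizes $Q^0$. By irreducibility its Lie algebra is all of $\ad\fm$, so $N\supset Q^0$. This forces $\pi(f)=1$, and the claim follows.

Fix $0<\delta<\frac1{32}$, and for $f\in\Gamma$ let $O(f)$ be the open set on which $\|f-1\|<\delta$. Every $y\in X$ lies in $O(f)$ for some visible $f$. Indeed, $H_{x,y}$ maps onto the infinite group $Q$, so the kernel is closed and not open. Every open neighbourhood of the identity of $H_{x,y}$ therefore contains a non-empty open set disjoint from the kernel, and this set meets the image of $\Gamma$.

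Now let $f,g$ be visible. By the claim, we can choose $h,h'\in\Gamma$ so that $p=[f,hgh^{-1}]$ and $q=[p,h'ph'^{-1}]$ are visible. On $O(f)\cup O(g)$, inequality (\ref{eq:comm}) gives first $\|p-1\|\le4\delta$ and then $\|q-1\|\le32\delta^2<\delta$. Thus $O(q)\supset O(f)\cup O(g)$. Applying this repeatedly to a finite cover, we obtain a visible element $f$ with $O(f)=X$.

\medskip
\textit{Step 2: No non-zero element of $\fs_x$ commutes with all of $\fl(x)$.}

The centralizer of $\fl(x)$ in $\fs_x$ is $H_x$-invariant, so if it is not zero it contains some $\fm$ as above. It is therefore enough to find $\eta\in\fl$ with $[\eta(x),\fm]\neq0$.

By Step 1 there is a visible $u$ with $\|u-1\|\le\frac18$. Regard $Q$ as a group of orthogonal matrices on $\fm$. Then $\bar u=\pi(u)$ satisfies $\|\bar u-1\|\le\frac14$. The operator $R_{\bar u}$ on $\ad\fm$ is not the identity, since $\bar u$ does not centralize $Q^0$. Hence $\phi(R_{\bar u})\ne0$. By irreducibility,
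\[
z\mapsto\sup_{q\in Q}|\phi(R_{\bar u})\Ad_qz|
\]
is a norm on $\ad\fm$. As $\pi(\Gamma)$ is dense, there is $c>0$ such that every $z\in\ad\fm$ has a conjugate $z'$ under $\pi(\Gamma)$ with $|\phi(R_{\bar u})z'|\ge c|z'|$.

Use Step 1 again to choose a visible $v=e^\zeta$, where $\zeta\in C(X,\fg)$ is so small that
\[
|\zeta|\le10^{-4},\qquad \bar\zeta:=\log\pi(v)\in\ad\fm,\qquad 0<|\bar\zeta|<\min\Big(10^{-4},\frac c{3000}\Big).
\]
Replacing $v$ by a conjugate in $\Gamma$, we may also assume that $|\phi(R_{\bar u})\bar\zeta|\ge c|\bar\zeta|$.

Theorem \ref{thm:halving}, applied to $u$ and $\zeta$, produces an element $\eta=\lim2^k\log W_k(u,v)$ of $\fl$. The same theorem, applied to $\bar u$ and $\bar\zeta$ with the group $Q$ and a one-point space, produces $\bar\eta=\lim2^k\log W_k(\bar u,\pi(v))$. By (\ref{eq:eta}),
\[
|\bar\eta|\ge c|\bar\zeta|-3000|\bar\zeta|^2>0 .
\]
The words are the same in both applications. Moreover, $\ad\log g=\log\Ad_g$ for $g$ near $1$, and this operator preserves $\fm$ when $g\in H_x$. Hence $\ad\eta(x)|_{\fm}=\bar\eta\neq0$.

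\medskip
\textit{Step 3: If $\xi$ is admissible and $\eta\in\fl$, then $[\xi,\eta]\in\fl$.}

Let $\mathcal B$ be the closed complex linear span of the functions $\Ad_f$, $f\in\Gamma$, in $C(X,\operatorname{End}\fg_{\mathbb C})$. It is a $*$-algebra. Fix $x,y\in X$. The pairs $(\Ad_{f(x)},\Ad_{f(y)})$ span a finite dimensional, hence closed, space. This space contains $(\Ad_g,\Ad_{g'})$ for every $(g,g')\in H_{x,y}$. Differentiating along $(e^{t\xi(x)},e^{t\xi(y)})$, we see that it contains $(\ad\xi(x),\ad\xi(y))$.

By Fell's theorem, $\ad\xi\in\mathcal B$. Taking real parts, $\ad\xi$ is a uniform limit of real linear combinations of the $\Ad_f$. These preserve the closed subspace $\fl$, and so does $\ad\xi$.

\medskip
\textit{Step 4: Every admissible $\xi$ lies in $\fl$.}

Consider the functions $C=-\sum_i(\ad\eta_i)^2$, where the sum is finite and $\eta_i\in\fl$. Their values are positive semi-definite operators on $\fg$. By Step 3 we have $C\xi\in\fl$, and also $C\fl\subset\fl$. Approximating $t/(1+t)$ by polynomials without constant term gives
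\begin{equation}\label{eq:resolvent}
\xi-(1+C)^{-1}\xi=C(1+C)^{-1}\xi\in\fl .
\end{equation}

Let $\varepsilon>0$ and $x\in X$. If the $\eta_i(x)$ span $\fl(x)$, then $C(x)$ preserves $\fs_x$, and by Step 2 it is positive definite there. Since $\xi(x)\in\fs_x$, a large multiple $C_x$ of this $C$ satisfies
\[
\langle(1+C_x)^{-1}\xi,\xi\rangle<\varepsilon^2
\]
at $x$, and hence in a neighbourhood of $x$. (If $\fs_x=0$, take $C_x=0$.) Cover $X$ by finitely many of these neighbourhoods, and let $C$ now be the sum of the corresponding $C_x$. Inversion reverses the order of positive definite operators. So at every point, for a suitable one of the $C_x$,
\[
|(1+C)^{-1}\xi|^2\le\langle(1+C)^{-1}\xi,\xi\rangle\le\langle(1+C_x)^{-1}\xi,\xi\rangle<\varepsilon^2 .
\]
By (\ref{eq:resolvent}), $\xi$ is within $\varepsilon$ of the closed space $\fl$. As $\varepsilon$ is arbitrary, $\xi\in\fl$.
\end{proof}

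For the converse we need $X$ to be large.

\begin{definition}
The group $\Gamma$ has \emph{independent generators} if each of its elements is a word in some $\beta_1,\dots,\beta_d\in\Gamma$ for which $(\beta_1,\dots,\beta_d):X\to G^d$ is onto.
\end{definition}

The word maps on $G^d$ have this property, with the $\beta_i$ the coordinate functions. So do the holonomies of piecewise analytic loops on an analytic manifold, when $G$ is connected. This is the decomposition into independent loops of \cite{ashtekar}. Such a loop lies in a finite graph, and the transports along the edges of the graph can be prescribed at will.

\begin{theorem}\label{thm:closure}
Suppose that $\Gamma$ has independent generators. For $f\in C(X,G)$, statements [a] and [b] below are equivalent. If $\Gamma$ is the group of word maps on $X=G^d$, they are also equivalent to [c].
\begin{itemize}
\item[a-] $f$ is a uniform limit of elements of $\Gamma$.
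\item[b-] $f=ge^\xi$ with $g\in\Gamma$ and $\xi$ admissible.
\item[c-] There is a path in $C(X,G)$ from an element of $\Gamma$ to $f$, all of whose points are pointwise limits of nets in $\Gamma$.
\end{itemize}
Moreover, the logarithm identifies a neighbourhood of $1$ in $\overline\Gamma$ with a neighbourhood of $0$ in the Lie algebra of admissible functions. Thus $\overline\Gamma$ is a Banach--Lie group.
\end{theorem}

\begin{proof}
$(b)\Rightarrow(a)$ is Theorem \ref{thm:main}, and the path $ge^{t\xi}$ then gives $(b)\Rightarrow(c)$. The other implications rest on the following statement, which is proved in the Appendix.

\begin{lemma}
For every closed subgroup $K\subset U(N)$ there is $\varepsilon>0$ with the following property. Let $d\geq 1$, and let $w:K^d\to K$ be a pointwise limit of word maps with $\|w-1\|<\varepsilon$ everywhere. If $H\subset K$ is a closed subgroup with Lie algebra $\fh$, and $h\in H^d$, then $\log w(h)\in[\fh,\fh]$.
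\end{lemma}

Take $\varepsilon<1$ as in the lemma for $K=G\times G$. Let $g\in\Gamma$ satisfy $\|g-1\|<\varepsilon$, and write $g=w(\beta_1,\dots,\beta_d)$ as in the definition. Then $w$ is within $\varepsilon$ of $1$ on $G^d$, and hence on $K^d$. Apply the lemma with $H=H_{x,y}$ and $h_i=(\beta_i(x),\beta_i(y))$. It shows that $\log g$ is admissible.

Admissibility is preserved by uniform limits. So every element of $\overline\Gamma$ at distance less than $\varepsilon$ from $1$ has an admissible logarithm. Together with Theorem \ref{thm:main}, this gives the last assertion. It also gives $(a)\Rightarrow(b)$, on choosing $g\in\Gamma$ within $\varepsilon$ of $f$.

For $(c)\Rightarrow(a)$, let $f_t$ be the path. The pointwise limits of word maps form a group. For $t,t'$ close enough, $f_t^{-1}f_{t'}$ belongs to this group and is within $\varepsilon$ of $1$. Applying it in each of the two factors gives a pointwise limit of word maps $K^d\to K$. By the lemma, $\log(f_t^{-1}f_{t'})$ is admissible, so $f_t^{-1}f_{t'}\in\overline\Gamma$. Subdividing the path, we get $f\in\overline\Gamma$.
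\end{proof}

We turn to the case where $G$ is connected and $\fg$ is simple. Call $\xi\in C(X,\fg)$ \emph{covariant} if $\xi(y)=\alpha\,\xi(x)$ whenever $\alpha\in\Aut(\fg)$ satisfies $\Ad_{f(y)}=\alpha\Ad_{f(x)}\alpha^{-1}$ for all $f\in\Gamma$. We have the following criterion.

\medskip
\noindent$(*)$\quad\textit{A covariant function which vanishes at every $x$ with $H_x\ne G$ is admissible.}
\medskip

To prove it, note that $\xi(y)\in\fs_y$ for all $y$, and that we may assume $H_x=G$. The intersection of $\fs_{x,y}$ with $\fg\oplus0$ is an ideal of $\fg$. If it is all of $\fg$, then $\fs_{x,y}=\fg\oplus\fs_y$, which contains $(\xi(x),\xi(y))$. If it is zero, then $\fs_{x,y}\cong\fs_y$ maps onto $\fg$, so by dimension $\fs_{x,y}$ is the graph of an automorphism $\alpha$ of $\fg$. This graph is invariant under $H_{x,y}$, which means that $\Ad_{f(y)}=\alpha\Ad_{f(x)}\alpha^{-1}$ for all $f$. Covariance then places $(\xi(x),\xi(y))$ on the graph.

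Every admissible function is covariant, since for related $x$ and $y$ the algebra $\fh_{x,y}$ lies in the graph of $\alpha$. For $SU(2)$ and $SO(3)$, proper closed subgroups have abelian Lie algebras, so for these groups $(*)$ describes all admissible functions.

In the next theorem, the \emph{word measure} of $w$ is the image of the Haar measure of $G^d$ under $w$. In gauge-theoretic terms it is the distribution of the holonomy of a loop under the uniform measure of \cite{ashtekar}.

\begin{theorem}\label{thm:simple}
Let $G$ be a compact connected Lie group with simple Lie algebra, either simply connected or adjoint, and let $d\ge2$.
\begin{itemize}
\item[a-] The Hausdorff limits of the images $w(G^d)$ of word maps are exactly the closed, connected, $\Aut(G)$-invariant subsets of $G$ which contain $1$.
\item[b-] Let $f:G^d\to G$ be a Borel map which commutes with $\Aut(G)$ and is unchanged when its arguments are multiplied by central elements. Then $f$ is the limit almost everywhere of a sequence of word maps.
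\item[c-] The weak limits of word measures are exactly the $\Aut(G)$-invariant probability measures on $G$.
\end{itemize}
\end{theorem}

\begin{proof}
The necessity of the conditions in [a] and [c] is clear.

Let $\mathsf A=\Aut(G)=\Aut(\fg)$, and let $\Omega\subset(\Ad G)^d$ be the set of tuples which generate a dense subgroup. For $d=2$, a theorem of Field \cite{field} says that $\Omega$ is non-empty and Zariski open. It is therefore open and of full measure. The same follows for $d>2$, since a tuple lies in $\Omega$ exactly when some pair of words in it generates a dense subgroup.

The compact group $\mathsf A$ acts freely on $\Omega$. So $\Omega\to\Omega/\mathsf A$ is a principal bundle over a manifold of positive dimension. We regard functions on $(\Ad G)^d$ as functions on $G^d$. By $(*)$ and Theorem \ref{thm:main}:

\medskip
\noindent$(**)$\quad\textit{If $\xi:(\Ad G)^d\to\fg$ is continuous, $\mathsf A$-equivariant and zero off $\Omega$, then $e^\xi$ is a uniform limit of word maps.}
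\medskip

To prove [a], give $G$ the Riemannian metric of the Killing form. Let $Y$ be a set as in the statement and let $\varepsilon>0$. The open $\varepsilon$-neighbourhood of $Y$ is connected, hence path connected. Choose in it a path $c:[0,1]\to G$ with $c(0)=1$ which passes within $\varepsilon$ of every point of $Y$. Take a continuous section $s$ of the bundle over an open ball $B$, and a continuous, compactly supported $\beta:B\to[0,1]$ which attains the value $1$. For $0\le t\le 1$ define
\[
f_t(\alpha\cdot s(b))=\alpha\big(c(t\beta(b))\big),\qquad \alpha\in\mathsf A,\ b\in B,
\]
and $f_t=1$ elsewhere. For $t,t'$ close enough, $\log(f_t^{-1}f_{t'})$ satisfies the hypothesis of $(**)$. Since $f_0=1$, the map $f_1$ is a uniform limit of word maps. Its image is $\mathsf A\cdot c([0,1])$, which is within $\varepsilon$ of $Y$ in the Hausdorff metric.

To prove [b], choose a Borel section $s$ of the whole bundle, and a bounded Borel right inverse $\operatorname{Log}$ of $\exp:\fg\to G$. The formula
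\[
\xi_0(\alpha\cdot s(b))=\alpha\operatorname{Log}f(s(b))
\]
defines a bounded equivariant function with $e^{\xi_0}=f$ on $\Omega$. Approximate $\xi_0$ in $L^1$ by continuous functions with compact support in $\Omega$. Averaging over $\mathsf A$ makes them equivariant and does not increase their distance from $\xi_0$. The exponential map is Lipschitz on $\fg$, so by $(**)$ the map $f$ is an $L^1$ limit of word maps. A subsequence converges almost everywhere.

To prove [c], let $\mu$ be an invariant probability measure. The image $\nu$ of Haar measure on $\Omega/\mathsf A$ has no atoms, so some Borel map $\psi:\Omega/\mathsf A\to G$ carries $\nu$ to $\mu$. Put $f(\alpha\cdot s(b))=\alpha(\psi(b))$, and $f=1$ off $\Omega$. In the coordinates $(\alpha,b)$, Haar measure is the product of the Haar measure of $\mathsf A$ with $\nu$. So the distribution of $f$ is $\int\alpha_*\mu\,d\alpha=\mu$, and [b] applies.
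\end{proof}

In particular, the expectations of single $SU(2)$ Wilson loops under the uniform measure are dense in $[-2,2]$. For two generators there is also a uniform statement.

\begin{corollary}
Let $\theta:SU(2)^2\to[-2,2]$ be continuous, invariant under simultaneous conjugation and under a change of sign of either argument, and equal to $2$ at the pairs which do not generate a dense subgroup. Then $\theta$ is a uniform limit of traces $\tr w(a,b)$ of single words.
\end{corollary}

\begin{proof}
If $a,b$ generate a dense subgroup, then $[a,b]\ne\pm1$. Let $J(a,b)$ be the traceless part of $[a,b]$, rescaled by a positive number to have eigenvalues $\pm i$. Put $\xi=\arccos(\theta/2)\,J$ at such pairs, and $\xi=0$ at all others. Then $\xi$ satisfies the hypothesis of $(**)$, and $\tr e^\xi=\theta$.
\end{proof}

\section*{Appendix}

We prove the lemma used in Theorem \ref{thm:closure}. The first half of the argument follows the classical proof of Jordan's theorem on finite linear groups.

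\begin{proof}[Proof of the lemma]
Call $g\in K$ \emph{small} if $g=e^\zeta$ with $\zeta$ in the Lie algebra $\fk$ of $K$ and $|\zeta|<\delta$. Here $\delta\le\frac14$ is fixed so that $\|\Ad_g-1\|<1/(1+\dim K)$ for all small $g$. The small elements form a neighbourhood of $1$. So there is a number $J$, depending only on $K$, such that among any $J+1$ elements of $K$ there are two whose quotient is small.

Let $\fs=[\fh,\fh]$, and let $S$ be the corresponding closed connected normal subgroup of $H$. Let
\[
\mathcal T=\{\tau\in\fk:\ |\tau|<\delta,\ [\tau,\fs]=0,\ e^\tau\in H\}.
\]
If $g=e^\zeta\in H$ is small, then $\ad\zeta=\log\Ad_g$ preserves $\fs$ and acts on it as an inner derivation. Thus $\zeta=\sigma+\tau$ with $\sigma\in\fs$ and $[\tau,\fs]=0$. As $\fs=[\fs,\fs]$, the element $\tau$ is orthogonal to $\fs$. We conclude that
\begin{equation}\label{eq:split}
\zeta=\sigma+\tau,\qquad \sigma\in\fs,\qquad\tau\in\mathcal T,\qquad|\tau|\le|\zeta| .
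\end{equation}

We claim that any two elements $\tau,\tau'\in\mathcal T$ commute. The elements $a=e^\tau$ and $b_0=e^{\tau'}$ lie in the centralizer $Z$ of $S$ in $H$, whose identity component $Z^0$ is a torus. On the Lie algebra of $Z^0$, the operator $\Ad_a$ is orthogonal and preserves a lattice, so its trace is an integer. By the choice of $\delta$ this trace equals the dimension. Hence $a$ centralizes $Z^0$.

By (\ref{eq:comm}), the elements $b_{j+1}=[a,b_j]$ of $Z$ tend to $1$, and $\|b_j-1\|\le\frac14$ for all $j$. Eventually one of them lies in $Z^0$, and then the next is $1$. Suppose that $b_{j+1}=1$ with $j\ge1$. Then $a$ commutes with $[a,b_{j-1}]$, and so with $b_{j-1}ab_{j-1}^{-1}$. Therefore each spectral projection $E$ of $a$ commutes with $b_{j-1}Eb_{j-1}^{-1}$. These two projections are at distance less than $1$, so they are equal. This gives $b_j=1$. Descending, we find $b_1=1$, and the claim follows on taking logarithms.

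Let $T\subset K$ be the closure of the exponential of the span of $\mathcal T$. It is a torus which is normalized by $H$ and commutes with $S$. By (\ref{eq:split}), the normal subgroup $ST$ of the compact group $HT$ contains all the small elements of $H$. Therefore $\Phi=HT/ST$ has order $m\le J$.

Now let $w$ be as in the lemma, with $\varepsilon<\frac12$ small enough that all values of $w$ are small. Being a pointwise limit of word maps, $w$ preserves every closed subgroup of $K$. In particular $w(h)\in H$, and we write $\log w(h)=\sigma+\tau$ as in (\ref{eq:split}). We have to show that $\tau=0$.

For $t\in T^d$ put $ht=(h_1t_1,\dots,h_dt_d)$ and $D(t)=w(h)^{-1}w(ht)$. Since $T$ is abelian and normalized by $H$, the map $D$ is a homomorphism $T^d\to T$ when $w$ is a word map. The same is then true for a pointwise limit of word maps. The image of $D$ is a group of unitary matrices within $2\varepsilon<1$ of the identity, so it is trivial. Thus $w(ht)=w(h)$ for all $t\in T^d$.

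The group $HT/S$ is an extension of $\Phi$ by the torus $\bar T=ST/S$. Its class in $H^2(\Phi,\bar T)$ is killed by $m$, and $\bar T$ is divisible. So the class comes from $H^2(\Phi,\bar T[m])$, where $\bar T[m]$ is the $m$-torsion subgroup. This means that $HT/S$ has a finite subgroup $\Psi$ which maps onto $\Phi$ and satisfies $\Psi\cap\bar T=\bar T[m]$.

Choose $t$ so that every $h_it_i$ maps into $\Psi$. Then $e^\sigma e^\tau=w(h)=w(ht)$ maps into $\Psi\cap\bar T$, so $e^{m\tau}\in S$. This element commutes with $S$, and the centre of a compact connected semi-simple group of rank $r$ has order at most $2^r$. Hence $e^\tau$ has order at most $2^NJ$. If $\varepsilon$ was chosen so that $2^NJ\,|\log w|<2\pi$ everywhere, which is a condition depending only on $K$, this forces $\tau=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abert} M. Ab\'ert, \textit{On the probability of satisfying a word in a group}, J. Group Theory 9 (2006), 685--694.

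\bibitem{agrachev} A. Agrachev, Yu. Baryshnikov and A. Sarychev, \textit{Ensemble controllability by Lie algebraic methods}, ESAIM Control Optim. Calc. Var. 22 (2016), 921--938.

\bibitem{ashtekar} A. Ashtekar and J. Lewandowski, \textit{Representation theory of analytic holonomy $C^*$-algebras}, in: Knots and Quantum Gravity, Oxford University Press, 1994; arXiv:gr-qc/9311010.

\bibitem{borel} A. Borel, \textit{On free subgroups of semi-simple groups}, Enseign. Math. 29 (1983), 151--164.

\bibitem{dibartolo} C. Di Bartolo, R. Gambini and J. Griego, \textit{The extended loop group: an infinite dimensional manifold associated with the loop space}, Comm. Math. Phys. 158 (1993), 217--240.

\bibitem{dixmier} J. Dixmier, \textit{$C^*$-algebras}, North-Holland, 1977.

\bibitem{elkasapy} A. Elkasapy and A. Thom, \textit{On the length of the shortest non-trivial element in the derived and the lower central series}, J. Group Theory 18 (2015), 793--804.

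\bibitem{fell} J. M. G. Fell, \textit{The structure of algebras of operator fields}, Acta Math. 106 (1961), 233--280.

\bibitem{ferguson} Le Baron O. Ferguson, \textit{Approximation by polynomials with integral coefficients}, Mathematical Surveys 17, American Mathematical Society, 1980.

\bibitem{field} M. Field, \textit{Generating sets for compact semisimple Lie groups}, Proc. Amer. Math. Soc. 127 (1999), 3361--3365.

\bibitem{hall} P. Hall, \textit{The Eulerian functions of a group}, Quart. J. Math. 7 (1936), 134--151.

\bibitem{keren} D. Keren, \textit{A unipotent witness: vanishing orders of word maps on $SU(2)$ and lengths in the lower central series}, arXiv:2611.28382.

\bibitem{kobayashi} S. Kobayashi, \textit{La connexion des vari\'et\'es fibr\'ees}, C. R. Acad. Sci. Paris 238 (1954).

\bibitem{kuperberg} G. Kuperberg, \textit{Breaking the cubic barrier in the Solovay--Kitaev algorithm}, arXiv:2306.13158.

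\bibitem{li} J.-S. Li and N. Khaneja, \textit{Control of inhomogeneous quantum ensembles}, Phys. Rev. A 73 (2006), 030302.

\bibitem{lubotzky} A. Lubotzky, \textit{Images of word maps in finite simple groups}, Glasgow Math. J. 56 (2014), 465--469.

\bibitem{maurer} W. D. Maurer and J. L. Rhodes, \textit{A property of finite simple non-abelian groups}, Proc. Amer. Math. Soc. 16 (1965), 552--554.

\bibitem{meneses} C. Meneses, \textit{Thin homotopy and the holonomy approach to gauge theories}, arXiv:1904.10822.

\bibitem{schilling} T. A. Schilling, \textit{Non-covariance of the generalized holonomies: examples}, J. Math. Phys. 37 (1996).

\bibitem{thom} A. Thom, \textit{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013), 424--433.

\bibitem{tlas} T. Tlas, \textit{On the holonomic equivalence of two curves}, arXiv:1311.6611.

\bibitem{yehuda} G. Yehuda, \textit{Improved almost laws for $SO(3)$}, arXiv:2607.15811.

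\end{thebibliography}

\end{document}
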